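\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand\G{\Gamma}
\newcommand\g{\gamma}
\newcommand\om{\omega}
\newcommand\Ra{\mathbb R}
\newcommand\inv{^{-1}}
\newcommand\sA{\mathcal A}
\newcommand\sD{\mathcal D}
\newcommand\sF{\mathcal F}
\newcommand\sZ{\mathcal Z}
\newcommand\fh{\mathfrak h}
\newcommand\fl{\mathfrak l}
\newcommand\fn{\mathfrak n}
\newcommand\fu{\mathfrak u}
\newcommand\fz{\mathfrak z}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Med}{Med}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

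\title[Classification of volume preserving actions]{Measurable classification
of ergodic volume preserving actions of higher rank groups and lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a lattice in a linear semisimple Lie group $J$ having no
simple factor of real rank less than two. We prove that every ergodic, volume
preserving $C^\infty$ action of $J$ or $\Gamma$ on a closed manifold is
measurably isomorphic to an affine action on a finite union of double coset
spaces $K\backslash H/\Lambda$ of the same dimension. We assume no
hyperbolicity, invariant geometric structure, dimension bound or analyticity.
This settles the measurable form of Zimmer's classification problem.

The main tool is a stability theorem for arbitrary $C^1$ actions of $\Gamma$
with an invariant measure. It shows in particular that having an invariant
probability measure is a $C^1$ open condition on actions of $\Gamma$.
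\end{abstract}

\maketitle

\section{{\bf Introduction}}

In what follows $J$ is the group of real points of a simply connected
semisimple algebraic $\Ra$-group, each simple factor of which has real rank
at least two, and $\G$ is a lattice in $J$, not necessarily cocompact. Our
main result is:

\begin{theorem}\label{main}
Let $\rho$ be a $C^\infty$ action of $J$ or $\G$ on a closed manifold $M$
which preserves a smooth volume $\mu$ and is ergodic. Then $(M,\mu,\rho)$ is
measurably isomorphic to an algebraic action of dimension $\dim M$.
\end{theorem}

\noindent{\bf Remark on the hypotheses:} Connected linear groups locally
isomorphic to $J$, and their lattices, are covered by pulling the action
back to $J$. Volumes are normalized to have mass one.

The models in the theorem are the following.

\begin{defn}\label{defn:algebraic}
{\bf a)} Let $H$ be a connected Lie group and $\widehat M$ a finite disjoint
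union of spaces $H/\Lambda_i$, with each $\Lambda_i$ a lattice, carrying an
$H$ invariant probability measure. A measure preserving diffeomorphism $f$ of
$\widehat M$ is {\em affine} if $f(hy)=\theta(h)f(y)$ for some automorphism
$\theta$ of $H$.

\noindent{\bf b)} Let $\G$ act affinely on $\widehat M$, or let $J$ act on
$\widehat M=H/\Lambda$ through a continuous homomorphism $J\to H$. Let $K$ be
a compact Lie group of affine diffeomorphisms commuting with the action and
acting essentially freely. The quotient action on $K\backslash\widehat M$ is
called an {\em algebraic action} of dimension $\dim H-\dim K$.
\end{defn}

The proof also identifies the derivative. The action of $\G$ on $\Lie(H)$
extends to $J$, and $\Lie(H)/\Lie(K)$ is the representation which cocycle
superrigidity attaches to $D\rho$.

Theorem \ref{main} rests on a weak form of local rigidity which is valid for
every action with an invariant measure.

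\begin{theorem}\label{persist}
Let $\rho$ be a $C^1$ action of $\G$ on a closed manifold $M$ with an ergodic
invariant probability measure $\nu$, and let $S$ be a finite symmetric
generating set of $\G$. There are $q,C>0$ such that for every action $\rho'$
sufficiently $C^1$ close to $\rho$ there is a measurable map $T:M\to M$ with
$T\circ\rho(\g)=\rho'(\g)\circ T$ $\nu$-almost everywhere for all $\g\in\G$,
and
$$\int d(Tx,x)^q\,d\nu(x)\le C\max_{s\in S}d_{C^0}(\rho(s),\rho'(s))^q.$$
\end{theorem}

\begin{corollary}
The actions which preserve a probability measure form an open subset of
$\Hom(\G,\operatorname{Diff}^1(M))$.
\end{corollary}

In his 1986 address \cite{Z2}, Zimmer asked whether the algebraic examples
and their modifications account for all ergodic volume preserving actions of
these groups; see also Gromov \cite{G}. Some modifications must be allowed,
since Katok and Lewis \cite{KL} and Benveniste \cite{B} made new actions by
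blowing up algebraic ones along invariant submanifolds. For this reason the
isomorphism in Theorem \ref{main} cannot in general be a homeomorphism.

Most progress on the question has come under additional hypotheses. Fisher
and Margulis \cite{FM3} proved that quasi-affine actions are locally rigid.
Anosov actions of lattices were classified on nilmanifolds, under a lifting
hypothesis, by Brown, Rodriguez Hertz and Wang \cite{BRHW}, and on arbitrary
manifolds, for simple $J$ and with an invariant volume, by Lee and Maldonado
\cite{LMa}. Damjanovi\'c, Spatzier, Vinhage and Xu \cite{DSVX} treated
accessible, totally partially hyperbolic actions of $J$. In low dimensions
there is the work of Brown, Fisher and Hurtado \cite{BFH} and of Brown and
Lee \cite{BL}. Lee and Miller \cite{LMi} recently proved that a smooth
measure preserving action with trivial superrigidity representation is
isometric.

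The closest result is due to Rodriguez Hertz and Wang \cite{RHW}. They prove
that an ergodic volume preserving {\em real analytic} action of $\G$ is
analytically conjugate to an algebraic one on an open set of full measure.
Their argument starts from the convergence of the formal linearizations given
by cocycle superrigidity, and this has no counterpart for smooth actions.
Theorem \ref{main} removes analyticity, with a measurable isomorphism as its
conclusion. We do not prove that the isomorphism is smooth on an open dense
set, which is the stronger form of the conjecture (see \cite{La}). As for
Theorem \ref{persist}, the case of a point mass is Stowe's theorem \cite{St},
and the persistence of absolutely continuous invariant measures is in
\cite{KLZ}.

The main difficulty in the smooth case lies in the directions on which the
superrigidity representation is trivial, since no stable manifold is tangent
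to them. We produce motions in these directions by applying the stability
theorem of section \ref{sec:stability} to the unperturbed action. Section
\ref{sec:stable} constructs groups acting along the other directions. Section
\ref{sec:centralizer} shows that enough of the neutral motions preserve
volume, and section \ref{sec:final} shows that all these motions generate a
Lie group with an orbit of full measure.

\section{\bf Spectral gap, cocycles and jets}

Here we collect the standard results we use, prove two estimates in $L^q$ for
small $q$, and pass to an extension on which the action is linear to high
order. Fix a finite symmetric generating set $S$ of $\G$. A {\em $\G$-space}
is a standard probability space with an ergodic measure preserving action. A
{\em module} is a finite dimensional real representation of $J$. Let $A$ be
the identity component of a maximal split torus of $J$. All closed manifolds
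are embedded in some $\Ra^D$, and $\Pi$ denotes a measurable nearest point
projection onto the manifold. Constants $C$ may change from line to line.

\subsection{Standard facts}\label{sub:facts}
We use the following three facts.

\smallskip\noindent{\bf (T)} The group $\G$ has property $(T)$. So the lazy
simple random walk $m_0$ on $\G$ has norm at most some $\lambda_0<1$ in every
unitary representation without invariant vectors. On every $\G$-space
$(X,\nu)$ we have $\operatorname{Var}(f)\le C\sum_{s\in S}\|f\circ s-f\|_2^2$,
with $C$ independent of $X$. In particular
$\nu(E)\le C\sum_s\nu(sE\triangle E)$ if $\nu(E)\le\frac12$. It also follows
that, for a continuous action on a Polish space, weak limits of ergodic
measures are ergodic.

\smallskip\noindent{\bf (M)} In an ergodic probability preserving action of
$J$, the lattice $\G$ is ergodic, and so is each $b\in A$ with nontrivial
projection to every simple factor. This is the Mautner phenomenon. By the
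rank hypothesis, every hyperplane in $A$ contains such a $b$.

\smallskip\noindent{\bf (B)} Let $W$ be a module. For $\g\in\G$ let $Q_\g$ be
the spectral projection for the eigenvalues of modulus greater than one. Then
$\bigcap_\g\ker Q_\g=W^J$. Indeed the intersection is a submodule by Borel
density, and it is trivial because $\G$ contains $\Ra$-regular elements
\cite{PR}. By Poincar\'e recurrence, every $\G$ invariant probability on $W$
is therefore carried by $W^J$, and every equivariant map from a $\G$-space to
$W$ is a constant in $W^J$.

\smallskip
We need Zimmer's cocycle superrigidity theorem \cite{Z1} in the form given in
\cite[Theorems 1.3 and 1.4]{FM1}.

\begin{theorem}\label{superrigid}
Let $J$ or $\G$ act ergodically, preserving a probability measure, and let
$\beta$ be a cocycle into a real algebraic group. Assume that
$\sup_g\log^+\|\beta(g,\cdot)\|$ is integrable when $g$ ranges over any
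compact set. Then $\beta$ is cohomologous to $\pi(g)c(g,x)$, where $\pi$ is a
continuous homomorphism of $J$ and $c$ takes values in a compact group
centralizing $\pi(J)$.
\end{theorem}

\noindent A semisimple group and a commuting compact group of affine maps
have a common fixed point. So an integrable cocycle of affine maps has an
invariant measurable section.

\subsection{Small moments}
For $0<q\le1$ put $\|f\|_q=(\int|f|^q)^{1/q}$; then $\|\cdot\|_q^q$ is
subadditive. For a family of functions we write $f=O_*(t)$ if there are
$q,C>0$ with $\|f\|_q\le Ct$ throughout the family. By H\"older's inequality
$O_*(t)O_*(t')=O_*(tt')$. Let $(X,\nu)$ be a $\G$-space.

\begin{lemma}\label{moment}
Given $L\ge1$ there are $q_0,C>0$ with the following property. Let $f,e\ge0$
be finite measurable functions with $f(sx)\le Lf(x)+e(x)$ for all $s\in S$,
and let $\nu(f>t)\le\frac12$. Then $\|f\|_q^q\le C(t^q+\|e\|_q^q)$ for all
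$q\le q_0$.
\end{lemma}

\begin{proof}
Truncating, we may assume $f$ is bounded. Put $F=f^q$. Applying (T) to the
level sets of $F$ above $t^q$ gives
$\int F\le t^q+C\sum_s\int|F\circ s-F|$. Moreover
$$\int|F\circ s-F|=2\int(F\circ s-F)_+\le2(L^q-1)\int F+2\int e^q.$$
For small $q$ the term containing $\int F$ is absorbed on the left.
\end{proof}

\begin{lemma}\label{H0}
Let $W$ be a module and $q$ small. For every $\eta\in L^q(X,W)$ there is
$w\in W^J$ with $\|\eta-w\|_q\le C_q\max_s\|\eta\circ s-s\eta\|_q$.
\end{lemma}

\begin{proof}
If $W=\Ra$ is trivial, let $w$ be a median of $\eta$ and apply Lemma
\ref{moment} to $(\eta-w)_\pm$. So assume $W^J=0$. If the claim fails, there
are $\eta_k$ with $\|\eta_k\|_q=1$ and $\|\eta_k\circ s-s\eta_k\|_q\to0$.
Their laws are tight, and by Lemma \ref{moment} the medians of $|\eta_k|$
stay away from zero. A limit law is then $\G$ invariant and not concentrated
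at $0$, contradicting (B).
\end{proof}

\subsection{The jet extension}\label{sub:jets}
Let $\rho$ be an action of $\G$ as in Theorem \ref{main}. Actions of $J$ are
treated in subsection \ref{sub:J}. Put $n=\dim M$ and $V=\Ra^n$. Let $N$ be a
large integer, to be fixed in subsection \ref{sub:charts}, and let $\sD$ be
the algebraic group of $N$-jets of diffeomorphisms of $(V,0)$.

Apply Theorem \ref{superrigid} to the cocycle of $N$-jets of $\rho$, and
conjugate the resulting reductive group into the Levi subgroup $GL(V)$ of
$\sD$. We obtain a module $(V,\pi)$, a compact group $K<GL(V)$ centralizing
$\pi(J)$, and a measurable family of invertible $N$-jets
$j_y:(M,y)\to(V,0)$ such that
$j_{\g y}\circ\rho(\g)\circ j_y\inv\in\pi(\g)K$.

The $N$-jets of maps $(M,y)\to(V,0)$ form a vector bundle $E$ over $M$, on
which $\G$ acts linearly by $\g x=\pi(\g)\circ x\circ\rho(\g)\inv$. So $\G$
acts smoothly on the closed manifold $Y=\mathbb P(E\oplus\Ra)$. Let
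$p:Y\to M$ be the projection. The invertible jets form an invariant open set
$Y^\circ$, which is a principal $\sD$-bundle. The set
$X=\{\kappa j_y:\kappa\in K,\ y\in M\}\subset Y^\circ$ carries an invariant
measure $\nu$, the product of Haar measure and $\mu$. Replacing $K$ by the
Mackey range of the compact cocycle, we assume that $\nu$ is ergodic. Note
that $K\backslash X=M$.

For $x\in Y^\circ$ let $\tau_x:V\to T_{p(x)}M$ be the derivative of $x\inv$.
Then $D\rho(\g)\tau_x=\tau_{\g x}\pi(\g)$. By Lemma \ref{moment} the norms of
$x$ and $\tau_x$ are $O_*(1)$ on $X$.

Over $X$, the bundle $TY$ is an extension of the module $V$ by the module
$\Lie(\sD)$, on which $J$ acts by conjugation. The splittings form an affine
bundle with integrable cocycle, so there is an invariant splitting. Hence
there are measurable isomorphisms
$$\sigma_x:W=V\oplus\Lie(\sD)\to T_xY$$
which carry the module structure of $W$ to the derivative of the action, and
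such that $Dp\circ\sigma_x$ is $\tau_x$ on $V$ and zero on $\Lie(\sD)$. By
Lemma \ref{moment}, $\sigma^{\pm1}=O_*(1)$.

Let $\sZ$ be the set of equivariant measurable maps $X\to Y$, modulo null
sets, and let $\Id$ denote the inclusion. For $T,T'\in\sZ$, Lemma
\ref{moment} shows that for each small $q$ the quantity $\|T-T'\|_q$ is
comparable to the median of $|T-T'|$. We fix one such $q$ and write
$\|T-T'\|$. If $T$ is near $\Id$, then $T$ takes values in $Y^\circ$ by
ergodicity. The same lemma then shows that, uniformly in $T$, the jets
$T(x)^{\pm1}$ are $O_*(1)$ and
\begin{equation}\label{frames}
\tau\circ T-\tau=O_*(\|T-\Id\|).
\end{equation}

\section{\bf Property T and stability of equivariant maps}
\label{sec:stability}

This section is independent of subsection \ref{sub:jets}. We show that an
almost equivariant map is near an equivariant one. A linearization as in
\cite{St} reduces the error on most of the space, but gives no control on
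the rest. We first explain how to repair the exceptional set by a majority
vote. The last subsection shows that equivariant maps are H\"older in an
averaged sense.

\subsection{Majority vote}
Let $(X,\nu)$ be a $\G$-space and let $\G$ act on a compact set
$Y\subset\Ra^D$, with each $s\in S$ being $L$-Lipschitz. For $T:X\to Y$ put
$$\partial T(x)=\max_{s\in S}|T(sx)-sT(x)|,\qquad T^\g(x)=\g\inv T(\g x).$$
Lemma \ref{vote} below is a metric version of the improvement of almost
invariant sets and almost automorphisms by Kun \cite{Ku} and Kun and Thom
\cite{KT}. It uses a finitary form of property $(T)$, of the kind introduced
in \cite{FM2}. Let $B_R$ be the ball of radius $R$ in $\G$.

\begin{lemma}\label{finitary}
Given $\theta>0$ there are $R$, $\delta>0$ and a probability $m$ on $B_{R-1}$,
with $m(1)>0$, such that the following holds. Let $b$ map $B_R$ to a Hilbert
space, with $\|b(s)-b(1)\|^2\le2$ for $s\in S$ and
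$$\big|\,\|b(\g)-b(\g')\|^2-\|b(\g\g'^{-1})-b(1)\|^2\big|\le\delta$$
whenever this is defined. Then
$\|\sum_\g m(\g)(b(\g s)-b(\g))\|^2\le\theta$ for $s\in S$.
\end{lemma}

\begin{proof}
Suppose first that $b$ is defined on $\G$ and $\delta=0$. Then
$b(\g)=\g\inv b(1)$ for an affine isometric action on the closed affine span
of $b$. By property $(T)$ there is a fixed point within a universal distance
of $b(1)$. So the conclusion holds with $\theta/2$ for $m=m_0^{*k}$ and $k$
large. Fix this $m$. If no $R$ and $\delta$ work, take counterexamples with
$R\to\infty$ and $\delta\to0$. A subsequence of the kernels
$\|b(\g)-b(\g')\|^2$ converges pointwise, and the limit contradicts the first
case.
\end{proof}

\begin{lemma}\label{vote}
There are $\varepsilon_0,C>0$, depending only on $S$ and $L$, such that if
$\nu(\partial T>t)\le\varepsilon\le\varepsilon_0$, then some $T':X\to Y$
satisfies $\nu(T'\ne T)\le C\varepsilon$ and
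$\nu(\partial T'>Ct)\le\varepsilon/2$.
\end{lemma}

\begin{proof}
Let $\theta$ be small and take $R,\delta,m$ from Lemma \ref{finitary}. Outside
a set $X_0$ of measure at most $|B_R|\varepsilon$, the points $T^\g(x)$ with
$\g\in B_R$ are within $r_0=2RL^Rt$ of each other. Put $\ell=2L^R$. Call $x$
{\em clean} at scale $r$ if no distance between two of these points lies in
$(r/\ell,r\ell]$. Among the scales $r=r_0\ell^{2i-1}$, $i\ge1$, a point of
$X_0$ fails to be clean for at most $|B_R|^2$, and the other points are clean
for all. So we can fix such an $r\le Ct$ for which the points that are not
clean have measure at most $\frac14\min(\delta,\theta)\varepsilon$.

For clean $x$, the condition $|T^\g(x)-T^{\g'}(x)|\le r$ defines an
equivalence relation $\g\sim_x\g'$ on $B_R$. Let $b(\g)(x)$ be the basis
vector of $\ell^2(2^{B_R})$ given by the class of $\g$, and let $b(\g)(x)=0$
if $x$ is not clean. Since $T^\g(x)=\g'^{-1}T^{\g\g'^{-1}}(\g'x)$, right
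multiplication by $\g'^{-1}$ carries $\sim_x$ to $\sim_{\g'x}$, where it is
defined, whenever $x$ and $\g'x$ are clean. Hence
$\varepsilon^{-1/2}b:B_R\to L^2(X,\ell^2(2^{B_R}))$ satisfies the hypotheses
of Lemma \ref{finitary}. Writing $f_s=\sum m(\g)b(\g s)$ and
$f_1=\sum m(\g)b(\g)$, we get $\|f_s-f_1\|_2^2\le\theta\varepsilon$.

Let $w(x)$ be the largest entry of $f_1(x)$. If $x$ and $sx$ are clean, then
$w(sx)$ is the largest entry of $f_s(x)$. So
$\|w\circ s-w\|_2^2\le2\theta\varepsilon$. Also $w=1$ outside $X_0$, so
$\int w\ge\frac78$ if $\varepsilon_0$ is small. By (T),
$\nu(w<\frac34)\le C'\theta\varepsilon$, with $C'$ depending only on $S$.

Order the support of $m$, starting with $1$. For clean $x$ put
$T'(x)=T^\g(x)$, where $\g$ is the first element lying in a class of largest
$m$-measure. Otherwise put $T'(x)=T(x)$. Then $T'=T$ outside $X_0$. Suppose
that $x$ and $sx$ are clean, that $w(x),w(sx)\ge\frac34$, and that
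$|f_s(x)-f_1(x)|<\frac12$. Then $f_s(x)$ and $f_1(x)$ have their largest
entry at the same class, so $|s\inv T'(sx)-T'(x)|\le r$. These conditions
hold for all $s$ outside a set of measure $C''\theta\varepsilon$, with $C''$
depending only on $S$. It remains to choose $\theta=1/(2C'')$.
\end{proof}

\begin{corollary}\label{repair}
There are $\varepsilon_1,q_0,C>0$, depending only on $S$ and $L$, such that
if $\nu(\partial T>t)\le\varepsilon_1$, then some $T'$ satisfies
$\nu(T'\ne T)\le\frac12$ and $\|\partial T'\|_q^q\le Ct^q$ for all
$q\le q_0$.
\end{corollary}

\begin{proof}
Iterate Lemma \ref{vote}. The resulting maps are eventually constant at
almost every point. Their limit satisfies $\nu(T'\ne T)\le2C\varepsilon_1$
and $\nu(\partial T'>C^kt)\le C'2^{-k}$ for all $k\ge0$.
\end{proof}

\subsection{The stability theorem}
Theorem \ref{persist} is the case $T=\Id$ of the next result. Here
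$\partial T(x)=\max_s|T(\rho(s)x)-\rho'(s)T(x)|$.

\begin{theorem}\label{stability}
Let $\rho$ be a $C^1$ action of $\G$ on a closed manifold $Y$ with an ergodic
invariant probability $\nu$. For every small $q>0$ there is $C$ such that the
following holds. If $\rho'$ is sufficiently $C^1$ close to $\rho$, and
$T:Y\to Y$ is measurable with $\|T-\Id\|_q$ sufficiently small, then there is
$T'$ with $T'\circ\rho(\g)=\rho'(\g)\circ T'$ almost everywhere for all $\g$,
and $\|T'-T\|_q\le C\|\partial T\|_q$.
\end{theorem}

\begin{proof}
Fix $q$ small enough for Lemma \ref{moment} and Corollary \ref{repair}, and
put $t=\|\partial T\|_q$. We may assume $t>0$. We claim that for every
$\theta>0$ there is $C_\theta$ such that, if $(\rho',T)$ is close enough to
$(\rho,\Id)$, then some $T^+$ satisfies
\begin{equation}\label{newton}
|T^+-T|\le C_\theta t,\qquad\nu(\partial T^+>\theta t)\le\varepsilon_1.
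\end{equation}

Suppose not. Take $(\rho_k,T_k)\to(\rho,\Id)$ for which \eqref{newton} fails
with $C_\theta=k$. The numbers $t_k=\|\partial T_k\|_q$ tend to zero. Write
$\g x$ for $\rho(\g)x$ and put
$$b_k(\g,x)=t_k\inv\big(T_k(\g x)-\rho_k(\g)T_k(x)\big).$$
For each $\g$ these functions are bounded in $L^q$. Up to errors which tend
to zero in measure, $b_k(\g,x)$ lies in $T_{\g x}Y$ and
$$b_k(\g\g',x)=b_k(\g,\g'x)+D\rho(\g)b_k(\g',x).$$
Consider the maps $\iota_k(x)=(x,(b_k(\g,\g'x))_{\g,\g'})$ into
$X'=Y\times(\Ra^D)^{\G\times\G}$. They are equivariant when $\G$ acts by
$\rho$ on $Y$ and by shifting the index $\g'$. The measures $\iota_{k*}\nu$
are tight. Pass to a limit $\nu'$, which is ergodic by (T). On $(X',\nu')$
the coordinates $b(\g,\cdot)$ of index $(\g,1)$ lie in $L^q$, are tangent to
$Y$, and satisfy the cocycle identity exactly. So the affine cocycle
$v\mapsto D\rho(\g)v-b(\g,\cdot)$ has an invariant section $\xi$, that is,
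$$b(s,\cdot)+\xi\circ s-D\rho(s)\xi=0\qquad(s\in S).$$

Approximate $\xi$ in measure by a bounded continuous section $\Xi$ of $TY$
over $X'$. We may assume that the open set on which
$|b(s,\cdot)+\Xi\circ s-D\rho(s)\Xi|<\theta/2$ for all $s$ has
$\nu'$-measure greater than $1-\varepsilon_1$. Put
$T_k^+=\Pi(T_k+t_k\,\Xi\circ\iota_k)$. Then
$$t_k\inv\big(T_k^+\circ s-\rho_k(s)T_k^+\big)
-\big(b(s,\cdot)+\Xi\circ s-D\rho(s)\Xi\big)\circ\iota_k\longrightarrow0$$
in measure. So $T_k^+$ satisfies \eqref{newton} for large $k$, with
$C_\theta=2\sup|\Xi|$. This contradiction proves the claim.

Apply Corollary \ref{repair} to $T^+$. If $\theta$ was chosen small, the
resulting map $T^*$ has $\|\partial T^*\|_q^q\le t^q/2$. On half of the space
$|T^*-T|\le C_\theta t$. So Lemma \ref{moment}, with
$e=\partial T+\partial T^*$, gives $\|T^*-T\|_q^q\le Ct^q$. Now iterate
$T\mapsto T^*$. The increments are bounded by a geometric series. Hence the
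iterates stay in the neighborhood where the claim holds, provided
$(\rho',T)$ is close enough to $(\rho,\Id)$, and they converge to the
required $T'$.
\end{proof}

\subsection{Regularity of equivariant maps}
A measurable conjugacy between two diffeomorphisms need not preserve stable
manifolds. The next proposition will show that maps equivariant under all of
$\G$ do.

\begin{proposition}\label{holder}
Let $\G$ act by Lipschitz maps on a compact metric space $X$ with an ergodic
invariant probability $\nu$, and smoothly on $M$. Let $f:X\to M$ be
measurable and equivariant. Assume there are a module $(V,\pi)$ and
measurable isomorphisms $\tau_x:V\to T_{f(x)}M$ with
$D\g\,\tau_x=\tau_{\g x}\pi(\g)$. Then there is $c>0$ such that, for all
small $q$ and any pair of random points $x,x'$ each having law $\nu$,
$$\|f(x)-f(x')\|_q\le C_q\|d(x,x')\|_q^c.$$
\end{proposition}

\begin{proof}
We find $q$ and $C$ with this property: if $F:X\to\Ra^D$ is Lipschitz and
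$\|F-f\|_q\le t$ with $t$ small, then some $F''$ satisfies
$\|F''-f\|_q^q\le t^q/2$ and $\Lip F''\le C(\Lip F+1)$. Iteration then gives
maps $F_k$ with $\|F_k-f\|_q\le C2^{-k}$ and $\Lip F_k\le C^{k+1}$, and the
proposition follows by optimizing in $k$.

Extend each $\g$ to a smooth compactly supported map of $\Ra^D$, equal to
$\g\circ\Pi$ near $M$, and put $F^\g(x)=\g\inv F(\g x)$. Then
$|F^\g-f|(x)\le C_\g|F-f|(\g x)$. By (T) there is a power $m$ of $m_0$ such
that, whenever $\nu(E)\le\frac14$, the set where
$\sum m(\g)1_E(\g x)\ge\frac12$ has measure at most $\nu(E)/100$. Let
$\Med F$ be the coordinatewise lower $m$-median of the maps $F^\g$. Then
$\Lip\Med F\le C\Lip F$, and there is $L'$ such that
$$\nu(|\Med F-f|>L'r)\le\tfrac1{100}\,\nu(|F-f|>r)
\quad\text{if }\nu(|F-f|>r)\le\tfrac14.$$
Fix $q$ with $L'^q\le2$, and let $\theta^q=\frac18$. By integration we may
take $F''=\Med F'$, provided that
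\begin{equation}\label{Fprime}
\nu(|F'-f|>\theta t)\le\tfrac14,\quad\|F'-f\|_q^q\le9t^q,\quad
\Lip F'\le C(\Lip F+1).
\end{equation}

Consider families of functions on $X$, indexed by the pairs $(F,t)$, whose
laws are tight. Call such a family {\em observable} if for every
$\varepsilon>0$ there is $C$ such that, for small $t$, the function is within
$\varepsilon$ of a $C(1+\Lip F/t)$-Lipschitz function outside a set of
measure $\varepsilon$. Fixed measurable functions are observable, and so are
the functions $(F^\g-F)/t$. Observability is preserved by continuous
operations and by limits in measure which are uniform in $(F,t)$.

It suffices to show that $(F-f)/t$ is observable. Indeed, let $\Xi$ then be a
Lipschitz approximation, radially truncated so that $|\Xi|^q\le8$. The map
$F'=F-t\Xi$ satisfies \eqref{Fprime}.

Let $\tau\eta$ be the part of $(F-f)/t$ tangent to $M$. In measure,
$$F^\g=f+t\,\tau\,\pi(\g)\inv\,\eta\circ\g+o(t).$$
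So $(F-f)/t-\tau\eta$ and all the functions
$\beta_\g=\pi(\g)\inv\eta\circ\g-\eta$ are observable. Since
$Q_\g\beta_{\g^k}\to-Q_\g\eta$ uniformly in measure, $Q_\g\eta$ is
observable. By (B) it remains to treat a real valued $\eta$ with $\pi$
trivial.

Choose $r_0$ so that $|\eta|\le r_0$ with probability close to one. Let
$\psi$ be the retraction of $\Ra$ onto $[-2r_0,2r_0]$ and put
$g(r)=\int\psi(\eta-r)\,d\nu$. On $[-r_0,r_0]$ the slope of $g$ is at most
$-\frac12$. Let $m'$ be a high power of $m_0$. By (T), applied to a finite
net of values of $r$, outside a set of small measure the sum
$\sum m'(\g)\psi(\eta(\g x)-r)$ is close to $g(r)$ for all $|r|\le r_0$.
Taking $r=\eta(x)$, we see that $\eta$ is close in measure to a $2$-Lipschitz
function of $\sum m'(\g)\psi(\beta_\g)$. So $\eta$ is observable.
\end{proof}

\section{\bf Groups acting along stable manifolds}\label{sec:stable}

We return to the setting of subsection \ref{sub:jets}. After inducing the
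action to $J$, we parametrize the stable manifolds and construct nilpotent
groups of measure preserving transformations which move points along them.
The use of the elements that are neutral along a coarse Lyapunov direction
goes back to Katok and Spatzier \cite{KS}, and the polynomial transition
maps are a form of the normal forms of Guysinsky and Katok \cite{GK}.
Rodriguez Hertz and Wang \cite{RHW} use ergodicity of these elements in the
same way, for analytic charts.

\subsection{Charts on the induced space}\label{sub:charts}
Fix a submultiplicative matrix norm on $J$ with $\|g\inv\|=\|g\|$. Let $\sF$
be a Borel fundamental domain for $J/\G$ consisting of elements of least norm
in their cosets. Lemma \ref{moment}, applied to $J/\G$, gives $\|h\|=O_*(1)$
on $\sF$. The induced $J$-space is $\Omega=\sF\times X$, with product
probability $\tilde\nu$ and ergodic action
$$g(h,x)=(gh\alpha\inv,\alpha x),\qquad\alpha=\alpha(g,h)\in\G.$$
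The group $K$ and the maps in $\sZ$ act through the second coordinate.

For $x\in Y^\circ$ let $e_x:V\to M$ be the composition of $\exp_{p(x)}$ with
a polynomial of degree at most $N$, chosen so that $e_x$ has $N$-jet $x\inv$.
For $\om=(h,x)$ put
$$p(\om)=p(x),\quad e_\om=e_x\circ\pi(h)\inv,\quad\tau_\om=De_\om(0),\quad
g_\om=\rho(\alpha(g,h)).$$
Thus $p(g\om)=g_\om p(\om)$, and $e_{\kappa\om}=e_\om\circ\kappa\inv$ for
$\kappa\in K$.

The letter $R$ will now denote a $K$ invariant function $\Omega\to[1,\infty)$
which is $O_*(1)$. We enlarge it finitely many times. For any sequence $g_k$
in $J$ we have $R(g_k\om)=e^{o(k)}$ almost everywhere, and
$\sum e^{-\varepsilon k}R(g_k\om)$ is again $O_*(1)$. We choose $R$ so that
$e_\om$ and its local inverse have $C^{N+2}$ norm at most $R(\om)$ on the
balls of radius $1/R(\om)$ about $0$ and $p(\om)$.

We have $\|\alpha(g,h)\|\le\|g\|^2\|h\|^2$, and by \cite{LMR} the word length
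of $\g\in\G$ is at most $C(1+\log\|\g\|)$. Hence
$\Lip(g_\om^{\pm1})\le R(\om)\|g\|^{C_0}$, where $C_0$ does not depend on
$N$. For $g$ in a fixed compact set, the higher derivatives of $g_\om$ are
also $O_*(1)$, and Taylor's formula gives
\begin{equation}\label{linear}
|g_\om e_\om(v)-e_{g\om}(\pi(g)v)|\le R(\om)|v|^{N+1}\qquad(v\in V).
\end{equation}
For $|v|\le1$ the derivatives of the two maps differ by at most
$R(\om)|v|^N$.

A {\em weight} is a nonzero weight of $A$ on $V\oplus\Lie(J)$, written
additively. A {\em ray} $\chi$ is the set of positive multiples of a weight,
and $V^\chi\subset V$ is the sum of the corresponding weight spaces. The
kernels of the weights are the {\em walls}, and they divide $A$ into chambers.
In each chamber we choose one element $a$ with $|\lambda(a)|\ge1$ for all
weights $\lambda$, taking inverse elements in opposite chambers. The letter
$a$ always denotes one of these. Put $V_a=\bigoplus_{\chi(a)<0}V^\chi$. Give
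$V$ a $K$ invariant inner product with orthogonal weight spaces. We now fix
$N\ge100$ so that
$$\|a\|^{C_0}\le e^{N/10}\quad\text{and}\quad\|\pi(a)\|\le e^{N/10}
\qquad\text{for all }a.$$
There is no circularity here, as there are only finitely many modules of
dimension $n$.

\subsection{Stable manifolds}

\begin{lemma}\label{leaves}
For almost every $\om$ the limit
$$\varphi_\om(v)=\lim_{k\to\infty}(a^k_\om)\inv e_{a^k\om}(\pi(a)^kv),
\qquad v\in V_a,$$
exists and is continuous in $v$. It does not depend on the choice of $a$ with
$v\in V_a$. Furthermore:
\begin{enumerate}
\item $|\varphi_\om(v)-e_\om(v)|\le R(\om)|v|^{N+1}$;
\item if $\{a^kga^{-k}\}_{k\ge0}$ is bounded, then
$g_\om\varphi_\om=\varphi_{g\om}\pi(g)$ on $V_a$ for almost every $\om$;
\item $\varphi_\om$ is a bijection from $V_a$ onto the set of $y\in M$ for
which $|a^k_\om y-p(a^k\om)|$ tends to zero exponentially.
\end{enumerate}
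\end{lemma}

\begin{proof}
By \eqref{linear}, consecutive terms differ by at most
$CR(\om)R(a^k\om)e^{-Nk/2}|v|^{N+1}$. This gives convergence, continuity and
(1). Applying \eqref{linear} to the elements $a^kga^{-k}$ gives (2). An $A$
equivariant family satisfying (1) is given by the displayed limit for any $a$
contracting $v$, which proves independence of $a$.

By (1) and (2), the point $\varphi_\om(v)$ has the property in (3).
Conversely let $y$ have that property, and put
$v_k=e_{a^k\om}\inv(a^k_\om y)$ for large $k$. Then
\begin{equation}\label{recursion}
v_{k+1}=\pi(a)v_k+O\big(R(a^k\om)|v_k|^{N+1}\big).
\end{equation}
Suppose $|v_k|\le e^{-ck+o(k)}$. Summing the errors forwards in $V_a$, and
backwards from infinity in the other weight spaces, improves $c$ to
$\min(2c,1)$. So we may take $c=1$. Then $\pi(a)^{-k}v_k$ converges to some
$v$, and $v_k-\pi(a)^kv=O(e^{-Nk})$. It follows that $v\in V_a$ and
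$y=\varphi_\om(v)$. If we start from $y=\varphi_\om(v')$, this limit is $v'$
by (1) and (2). So $\varphi_\om$ is injective.
\end{proof}

Let $A_0$ be a countable dense subgroup of $A$ which contains the elements
$a$ and meets every wall densely. Any given element of $A$ can be added to it.
Call a point {\em typical} if it lies in a fixed $A_0\times K$ invariant
conull set on which the almost everywhere statements that we use hold.

\begin{lemma}\label{transition}
Let $\om,\om'$ be typical, with the same coordinate in $\sF$, and let
$p(\om')=\varphi_\om(v)$ with $v\in V_a$. There are a polynomial
diffeomorphism $P=P(\om,\om')$ of $V_a$ of degree at most $N$, and an
endomorphism $B=B(\om,\om')$ of $V$, such that:
\begin{enumerate}
\item $\varphi_{\om'}=\varphi_\om\circ P$ on $V_a$;
\item replacing $(\om,\om')$ by $(b\om,b\om')$, with $b\in A_0$, conjugates
$P$ and $B$ by $\pi(b)$;
\item if $R'=R(\om)R(\om')$ and $|v|\le1/R'$, then $|P(w)|\le1$ for
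$|w|\le1/R'$, and $|\tau_{\om'}-\tau_\om B|\le R'|v|$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{leaves}(3), formula (1) defines a bijection $P$. For large $k$
the map $\Theta_k=e_{a^k\om}\inv e_{a^k\om'}$ is defined on a ball of radius
$e^{-o(k)}$, where its $C^{N+1}$ norm is $e^{o(k)}$. By \eqref{linear}, the
value and the derivative of $\Theta_{k+1}\pi(a)-\pi(a)\Theta_k$ at a point
$w$ are bounded by $R(a^k\om)R(a^k\om')(e^{-k}|v|+|w|)^N$. So the maps
$\pi(a)^{-k}\Theta_k\pi(a)^k$ and their first derivatives converge at each
point of $V_a$. By the proof of Lemma \ref{leaves}(3), their limit on $V_a$
is $P$. Let $B$ be the limit of their derivatives at $0$.

Replacing $\Theta_k$ by its Taylor polynomial of degree $N$ does not change
the limit on $V_a$. So $P$ is a polynomial of degree at most $N$, and by
symmetry so is $P\inv$. Statement (2) follows from \eqref{linear} for $b$.
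Finally, replace $R$ by a large power of $\sum e^{-\varepsilon k}R(a^k\om)$,
with $\varepsilon$ small. For $|v|,|w|\le1/R'$ the estimates above then hold
from $k=0$ on. Summing them bounds $P(w)-\Theta_0(w)$ by $R'(|v|+|w|)^N$ and
$B-D\Theta_0(0)$ by $R'|v|^N$, which gives (3).
\end{proof}

For points with the same coordinate in $\sF$ put
$$\Delta(\om,\om')=|p(\om)-p(\om')|+|\tau_\om-\tau_{\om'}|,$$
and write $\om\sim_a\om'$ if $\Delta(a^k\om,a^k\om')\to0$ exponentially. For
fixed $g$ we have $\Delta(g\om,g\om')\le R(\om)R(\om')\Delta(\om,\om')$. So
$\sim_a$ is an $A_0\times K$ invariant equivalence relation on typical points.

\begin{lemma}\label{lift}
In the setting of Lemma \ref{transition} there is a unique $\kappa\in K$ with
$\kappa\om'\sim_a\om$. If $\kappa=1$, then $\pi(a)^kB\pi(a)^{-k}\to1$
exponentially.
\end{lemma}

\begin{proof}
Put $B_k=\pi(a)^kB\pi(a)^{-k}$. By (2) and (3) of Lemma \ref{transition},
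$\tau_{a^k\om'}-\tau_{a^k\om}B_k$ is exponentially small. Thus $B_k$ grows
subexponentially. Conjugation by $\pi(a)$ is diagonalizable with positive
eigenvalues, so $B_k$ converges exponentially to some $\kappa$. By Lusin's
theorem there is a compact subset of $\sF\times M$, of measure at least
$\frac34$, on which the coset $\tau K$ depends continuously on the point. By
the ergodic theorem, both $a^k\om$ and $a^k\om'$ lie over it for infinitely
many $k$. Hence $\kappa\in K$. Since
$\tau_{\kappa\om'}=\tau_{\om'}\kappa\inv$, both existence and uniqueness
follow.
\end{proof}

We also need Pesin's absolute continuity theorem, for coarse Lyapunov
directions. In the present setting it has a short proof.

\begin{lemma}\label{ac}
For each ray $\chi$, the map $((h,x),v)\mapsto(h,\varphi_{(h,x)}(v))$ from
$\Omega\times V^\chi$ to $\sF\times M$ pulls null sets back to null sets.
\end{lemma}

\begin{proof}
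We first prove this with $V_a$ in place of $V^\chi$. By equivariance it is
enough to consider the unit ball of $V_a$. Write $v=v^s+v^c$ with
$v^s\in V_a$ and $v^c\perp V_a$, and put
$$O_k=\{v:|v^s|\le1,\ |\pi(a)^kv^c|\le e^{-k/2}\},\qquad
\psi_{k,\om}=(a^k_\om)\inv e_{a^k\om}\pi(a)^k.$$
Given $\varepsilon$, choose $C_1$ so that each of the sets
$$\Omega_k=\{\om:R(a^k\om)\le C_1,\ R(a^i\om)\le C_1e^{i/10}
\text{ for all }i\ge0\}$$
has measure at least $1-\varepsilon$. Constants may depend on $C_1$ in this
proof.

Let $\om\in\Omega_k$ and $v\in O_k$. For $i\le k$ we have
$|\pi(a)^iv|\le2e^{-i/2}$. By \eqref{linear}, the point
$a^i_\om\psi_{k,\om}(v)$ is then within $Ce^{-i/3}$ of $p(a^i\om)$, and
within $Ce^{-k/2}$ when $i=k$. Suppose $\om,\om'\in\Omega_k$ have the same
coordinate in $\sF$ and $\psi_{k,\om}(O_k)$ meets $\psi_{k,\om'}(O_k)$. Then
$|p(a^i\om')-p(a^i\om)|$ satisfies the same bounds. Apply \eqref{recursion}
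to $v_i=e_{a^i\om}\inv p(a^i\om')$, starting at a bounded value of $i$. It
gives $|\pi(a)^{-k}v_k|\le C$, while $|v_k|\le Ce^{-k/2}$. So
$p(\om')\in\psi_{k,\om}(CO_k)$.

Since $\rho$ and $\pi$ preserve volume, for large $k$ the map $\psi_{k,\om}$
is injective on $CO_k$, with Jacobian bounded above and below. So, in each
fiber over $\sF$, the points $\om'\in\Omega_k$ for which $\psi_{k,\om'}(O_k)$
contains a given point of $M$ have measure at most $C\operatorname{vol}(O_k)$.
Therefore $\psi_k$ sends the product of $\tilde\nu|_{\Omega_k}$ and
normalized volume on $O_k$ to a measure of density at most $C$. Also
$\psi_{k,\om}(v)-\varphi_\om(v^s)\to0$ uniformly on $\Omega_k\times O_k$.
Indeed $|\psi_{k,\om}(v)-\psi_{i,\om}(v)|\le Ce^{-i}$ for $i\le k$, and
$|v^c|\le e^{-k/2}$. Passing to a weak limit, we see that the law of
$(h,\varphi_\om(v^s))$ has a singular part of mass at most $\varepsilon$.
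This proves the statement for $V_a$.

Now let $\Sigma$ be the set of all weights in a closed convex cone on which
$a$ is negative, and suppose the statement holds for the sum $V^\Sigma$ of
their weight spaces. Let $\Sigma'$ be obtained by removing an extreme ray of
the cone spanned by $\Sigma$. We prove the statement for $V^{\Sigma'}$. This
suffices, since any $\chi$ is reached by such steps.

Let $v\in V^\Sigma$ and let $P$ be as in Lemma \ref{transition}. If all
weights in $\Sigma$ are negative on $b\in A_0$, then (2) and (3) of that
lemma show that the coefficients of $\pi(b)^kP\pi(b)^{-k}$ grow
subexponentially. So if $P$ contains a monomial with input weights
$\lambda_1,\dots,\lambda_i$ and output weight $\lambda$, then
$\lambda-\sum\lambda_j$ lies in the cone spanned by $\Sigma$. When $i\ge1$
and all $\lambda_j$ are in $\Sigma'$, this forces $\lambda\in\Sigma'$. Hence
$P$ restricts to a local diffeomorphism $V^{\Sigma'}\to v+V^{\Sigma'}$.

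Let $E\subset\sF\times M$ be null; we may take it $a$ invariant. Let
$\Omega'$ be the set of $\om'=(h,x')$ such that $(h,\varphi_{\om'}(w))\notin E$
for almost every $w\in V^{\Sigma'}$. By Fubini's theorem and the last
paragraph, for almost every $(\om,v)\in\Omega\times V^\Sigma$ the points over
$\varphi_\om(v)$ lie in $\Omega'$. So $\Omega'$ is not null. It is $a$
invariant, hence conull.
\end{proof}

\subsection{The nilpotent groups}
Let $\sA_0$ be the Polish group of measure preserving automorphisms of
$\Omega$ which fix the coordinate in $\sF$. It is normalized by $J$. We say
that $a$ {\em contracts} $u\in\sA_0$ if $a^kua^{-k}\to1$. We have:
\begin{equation}\label{unique}
\text{if $a$ contracts $u$ and $u'$, and $p\circ u=p\circ u'$, then $u=u'$.}
\end{equation}
Indeed $uu'^{-1}\om=\kappa(\om)\om$ for a function $\kappa:\Omega\to K$, and
conjugation by $a$ does not change the law of $\kappa$. Below we use without
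comment that Borel homomorphisms between Polish groups are continuous.

\begin{proposition}\label{groups}
For each $a$ there are a connected Lie group $U_a$, continuously embedded in
$\sA_0$, and a diffeomorphism $v\mapsto u_v$ from $V_a$ to $U_a$, such that:
\begin{enumerate}
\item $p(u_v\om)=\varphi_\om(v)$ almost everywhere;
\item $gu_vg\inv=u_{\pi(g)v}$ if $\{a^kga^{-k}\}_{k\ge0}$ is bounded, and
$\kappa u_v\kappa\inv=u_{\kappa v}$ for $\kappa\in K$;
\item if $\chi(a)<0$, then $U^\chi=\{u_v:v\in V^\chi\}$ is a Lie subgroup
which, with its parametrization, is independent of $a$;
\item for fixed $v\in V^\chi$ there is $c>0$ with
$\Delta(\om,u_{\pi(a^s)v}\om)=O_*(e^{-cs})$ for $s\ge0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\chi$ and one $a$ with $\chi(a)<0$. Define $U^\chi$ as the set of measure
preserving maps $u$ of $\Omega$ such that $u\om\sim_a\om$ and
$p(u\om)=\varphi_\om(v)$ almost everywhere, for some constant $v\in V^\chi$.
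By Lemma \ref{lift}, $v$ determines $u$. So $A\times K$ normalizes $U^\chi$,
acting linearly on $v$, and $\ker\chi$ centralizes it.

By Lemmas \ref{lift} and \ref{ac}, these two conditions define a measurable
map $u_v$ for almost every $v\in V^\chi$. Take an ergodic
$b\in A_0\cap\ker\chi$. The measures $u_{v*}\tilde\nu$ are $b$ invariant.
Their average against a $K$ invariant Gaussian is $K$ invariant, and its
projection to $\sF\times M$ is absolutely continuous. So this average is
absolutely continuous, hence equal to $\tilde\nu$. Since $\tilde\nu$ is
extremal, $u_v\in U^\chi$ for almost every $v$.

Let $u\in U^\chi$ and $\chi(a')<0$. The coefficients of $P(\om,u\om)$ and
$B(\om,u\om)$, formed using $a'$, are eigenfunctions of $A_0\cap\ker\chi$
with positive eigenvalues. By recurrence and (M) they are constant, and the
resulting maps $P_u$ and $B_u$ commute with $\pi(\ker\chi)$. In particular
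$P_u$ preserves $V^\chi$. Now $p(u_{v'}u\om)=\varphi_\om(P_uv')$, so $U^\chi$
is closed under composition. Also $p(\om)=\varphi_{u\om}(P_u\inv0)$, so by
Lemma \ref{lift} the point $u\om$ determines $\om$. Hence $u$ is invertible
and $u\inv\in U^\chi$.

Thus $U^\chi$ is a Borel subgroup of $\sA_0$, and Lebesgue measure in the
parameter $v$ is quasi-invariant under right translations. By the
Mackey--Weil theorem \cite[Theorem 7.1]{Ma1}, $U^\chi$ is a second countable
locally compact group in a topology with the same Borel sets. Composition
with the maps $P_u$ represents it faithfully on a space of polynomials of
degree at most $N$, so it is a Lie group acting smoothly on $V^\chi$. The
orbit of $0$ is free and conull, hence open. It is $\pi(a)$ invariant, hence
all of $V^\chi$. So $v\mapsto u_v$ is a diffeomorphism onto $U^\chi$.
Statement (4) follows from Lemma \ref{transition}(3) and Lemma \ref{lift}. It
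holds for every $a$ with $\chi(a)<0$, because $\ker\chi$ centralizes $U^\chi$.

Now let $a$ be arbitrary and let $U_a$ be generated by the $U^\chi$ with
$\chi(a)<0$. Each $u\in U_a$ is contracted by $a$, and satisfies
$\varphi_{u\om}=\varphi_\om P_u$ for a constant polynomial $P_u$, which has
degree at most $N$ by Lemma \ref{transition}. By \eqref{unique}, $P_u(0)$
determines $u$. So $U_a$ is a linear group generated by connected Lie
subgroups. It is therefore a connected Lie group, and $u\mapsto P_u(0)$ is an
injective immersion into $V_a$. The image of its derivative contains each
$V^\chi$. Hence this map and the product map $\prod U^\chi\to U_a$ are local
diffeomorphisms at the identity. They commute with the contraction $a$, so
they are diffeomorphisms. Finally (2) follows from Lemma \ref{leaves}(2) and
\eqref{unique}.
\end{proof}

\begin{lemma}\label{maximal}
Let $\chi(a)<0$ and let $u\in\sA_0$ commute with $\ker\chi$. If $a$ contracts
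$u$ and $p\circ a^kua^{-k}-p=O_*(e^{-ck})$ for some $c>0$, then
$u\in U^\chi$.
\end{lemma}

\begin{proof}
By the Borel--Cantelli lemma and Lemma \ref{leaves}(3), we have
$p(u\om)=\varphi_\om(v(\om))$ with $v(\om)\in V_a$. For $b\in\ker\chi$ we get
$v(b\om)=\pi(b)v(\om)$. By recurrence and (M), $v$ is a constant in $V^\chi$.
Now apply \eqref{unique}.
\end{proof}

For $T\in\sZ$ near $\Id$, define $e^T_\om$, $\tau^T_\om$ and $\varphi^T_\om$
using the jet $T(x)$ in place of $x$. Estimate \eqref{linear} and Lemma
\ref{leaves} hold for these, with $R=O_*(1)$ uniformly in $T$.

\begin{lemma}\label{transport}
For $T\in\sZ$ near $\Id$ there is a map $\Phi:V^\chi\to V^\chi$ such that
$pT(u_v\om)=\varphi^T_\om(\Phi(v))$ almost everywhere, for each $v$. Every
$w\in V^\chi$ equals $\Phi(v)$ for some $v$, which can be chosen to tend to
$0$ with $w$, uniformly in $T$.
\end{lemma}

\begin{proof}
The map $x\mapsto\tau_x$ embeds $X$ equivariantly in the closed manifold
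$\mathbb P(\Hom(V,TM)\oplus\Ra)$. Apply Proposition \ref{holder} there to
$f=pT$. With Proposition \ref{groups}(4), it shows that
$pT(a^ku_v\om)-pT(a^k\om)$ tends to zero exponentially almost everywhere. The
existence of $\Phi$ now follows as in Lemma \ref{maximal}, and $\Phi$ commutes
with $\pi(A)$.

If $|v|,|\Phi(v)|\le r$, then
$$pT\circ u_v-pT=\tau^T\Phi(v)+O_*(r^2),\qquad p\circ u_v-p=\tau v+O_*(r^2).$$
Fix a small $r$. For $T$ near $\Id$ these formulas give $|\Phi(v)-v|\le r/4$.
If $|v|\le r/2$, the path $\Phi(\pi(a^s)v)=\pi(a^s)\Phi(v)$, $s\ge0$, is
continuous, tends to $0$, and can never have norm $r$. So
$|\Phi(v)-v|\le r/4$ on the whole ball of radius $r/2$.

On this ball $\Phi$ is continuous. Indeed, if $v_k\to v$ and
$\Phi(v_k)\to w$, then $pT\circ u_{v_k}\to pT\circ u_v$ in measure, so
$\varphi^T_\om(w)=\varphi^T_\om(\Phi(v))$ and $w=\Phi(v)$. By Brouwer's
theorem the image of the ball contains the ball of radius $r/4$. The last
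assertion follows by applying $\pi(a^s)$.
\end{proof}

By \eqref{linear}, for $g$ in a compact subset of $J$ and $|\Phi(v)|\le1$,
\begin{equation}\label{move}
pT\circ gu_vg\inv=pT+\tau^T\pi(g)\Phi(v)+O_*(|\Phi(v)|^2).
\end{equation}
When $T=\Id$ we have $\Phi(v)=v$.

\section{\bf The centralizer}\label{sec:centralizer}

Let $Z$ be the centralizer of $\G$ in $\Aut(X,\nu)$. We view it as a subset
of $\sZ$, and also as the centralizer of $J$ in $\sA_0$. We show that $Z$ is
a Lie group which moves points in every direction of $V^J$. Theorem
\ref{stability} provides many elements of $\sZ$, and an entropy estimate
shows that enough of them preserve the measure.

\subsection{Equivariant maps near the identity}

\begin{lemma}\label{tangent}
Let $\delta$ be small and let $T\in\sZ$ satisfy $\|T-\Id\|\le\delta$.
\begin{enumerate}
\item If $T'\in\sZ$ and $\|T'-\Id\|\le\delta$, there is $w\in W^J$, with
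$|w|$ comparable to $\|T'-T\|$, such that $T'-T=\sigma w+O_*(\delta|w|)$.
\item If $w\in W^J$ and $|w|\le\delta$, there is $T'\in\sZ$ such that
$T'-T=\sigma w+O_*(\delta|w|)$.
\item There is $d(T)\in V^J$, with $|d(T)|\le C\|T-\Id\|$, such that
$pT-p=\tau d(T)+O_*(|d(T)|^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $\sigma\eta$ for the orthogonal projection of $T'-T$ to $T_xY$. By
Taylor's formula, both $T'-T-\sigma\eta$ and $\eta\circ s-s\eta$ are
$O_*(\delta\|T'-T\|)$. Now apply Lemma \ref{H0}. Statement (3) is proved in
the same way, using the equivariant maps $p$ and $pT$ into $M$.

(2) The map $T_1=\Pi(T+\sigma w)$ differs from $T+\sigma w$ by at most
$C|\sigma w|(|\sigma w|+|T-\Id|)$, which is $O_*(\delta|w|)$. Since $\sigma w$
is an invariant vector field, also $\partial T_1=O_*(\delta|w|)$. Apply
Theorem \ref{stability} to $T_1$, without perturbing the action on $Y$.
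\end{proof}

\begin{proposition}\label{Zlie}
The group $Z$ is a Lie group. Every $z\in\sZ$ near $\Id$ with $z_*\nu=\nu$
belongs to $Z$.
\end{proposition}

\begin{proof}
By Lemma \ref{tangent}(1), each ball of radius $t$ in $\sZ$ near $\Id$ is
covered by boundedly many balls of radius $t/2$. So the Polish group $Z$ has
a totally bounded neighborhood of the identity, and is locally compact. If
$z\to\Id$ through measure preserving maps, then $\sigma\circ z\to\sigma$ in
$L^q$. Let $w(z)$ be the vector which Lemma \ref{tangent}(1) gives for the
pair $\Id,z$. From $z^2-\Id=(z-\Id)\circ z+(z-\Id)$ we get
\begin{equation}\label{doubling}
w(z^2)=2w(z)+o(|w(z)|).
\end{equation}
So $Z$ has no small subgroups, and is a Lie group \cite{MZ}.

Now let $z\in\sZ$ be near $\Id$ and preserve $\nu$. We construct a left
inverse, starting from $T_0=\Id$. Given $T_k\in\sZ$ near $\Id$, Lemma
\ref{tangent}(1) gives $w$ such that $\Id-T_kz$ equals $\sigma w$ up to a
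small multiple of $|w|$. Part (2) gives $T_{k+1}\in\sZ$ such that the same is
true of $T_{k+1}-T_k$. Since $\sigma\circ z$ is close to $\sigma$, we obtain
$\|\Id-T_{k+1}z\|\le\frac12\|\Id-T_kz\|$. So the $T_k$ stay near $\Id$ and
converge to a map $T$ with $Tz=\Id$.
\end{proof}

\begin{lemma}\label{derivative}
Let $\fz=\Lie(Z)$. There is a map $d_0:\fz\to V^J$, linear on each line, such
that for small $\xi\in\fz$
$$\|\exp\xi-\Id\|\le C|\xi|^{1/2},\qquad
|d(\exp\xi)-d_0(\xi)|\le C|\xi|^{1/2}|d(\exp\xi)|.$$
In particular $p\circ\exp(t\xi)=p+t\,\tau d_0(\xi)+O_*(|t|^{3/2})$ for fixed
$\xi$ and small $t$.
\end{lemma}

\begin{proof}
The first estimate follows from \eqref{doubling}. By \eqref{frames} and Lemma
\ref{tangent}(3),
$$|d(zz')-d(z)-d(z')|\le C(|d(z)|+|d(z')|)(\|z-\Id\|+\|z'-\Id\|).$$
So consecutive terms of the sequence $2^kd(\exp2^{-k}\xi)$ have relative
difference at most $C2^{-k/2}|\xi|^{1/2}$. Let $d_0(\xi)$ be its limit. By
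the same inequality $d_0$ is additive on each line. It is bounded near $0$,
so it is linear on each line.
\end{proof}

\begin{lemma}\label{liftT}
Let $T\in\sZ$ be near $\Id$ and suppose $(pT)_*\nu=\mu$. Then $pT=pz$ for
some $z\in Z$, which tends to $\Id$ as $T$ does.
\end{lemma}

\begin{proof}
Choose $x$ according to $\nu$, and $x'$ uniformly in the fiber of $X$ over
$pT(x)$. This defines a $\G$ invariant measure on $X\times X$ with both
marginals $\nu$. Write $T(x)=\beta x'$ with $\beta\in\sD$. The action of $\g$
conjugates $\beta$ by $\pi(\g)$. By (B), on an ergodic component $\beta$ is a
constant commuting with $\pi(J)$. Hence $z=\beta\inv T$ lies in $\sZ$ and
preserves $\nu$.

As $T\to\Id$ we have $\beta_*\nu=T_*\nu\to\nu$. The group $\sD$ acts properly
on $Y^\circ$ and the stabilizer of $\nu$ is $K$, so $\beta$ approaches $K$.
After multiplying $\beta$ on the right by an element of $K$, we have
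$z\to\Id$. Then $z\in Z$ by Proposition \ref{Zlie}.
\end{proof}

\subsection{Entropy and preservation of volume}
We estimate dimension by adding conditional entropies at successive scales,
as in the method of local entropy averages \cite{HS}.

\begin{theorem}\label{span}
The set $d_0(\fz)$ spans $V^J$.
\end{theorem}

\begin{proof}
Let $w_1,\dots,w_l$ be a basis of $V^J$. Complete it to a basis
$w_1,\dots,w_n$ of $V$ by vectors $w_i\in\pi(g_i)V^{\chi_i}$; this is
possible because the translates of the nonzero weight spaces span the
nontrivial summands. Let $\ell$ be a large integer and put
$I=\{0,\frac1\ell,\dots,\frac{\ell-1}\ell\}$. Let $t_0$ be small depending on
$\ell$, and put $t_j=t_0\ell^{-j}$. All constants in this proof, including
those in $O_*$, are independent of $\ell$, $t_0$ and $j$.

Choose $r^0,r^1,\dots$ independently and uniformly in $I^l$. Using Lemma
\ref{tangent}(2), define maps $T_j\in\sZ$, depending on $r^0,\dots,r^{j-1}$,
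by $T_0=\Id$ and
$$T_{j+1}=T_j+t_j\,\sigma\Big(\sum_{i\le l}r^j_iw_i\Big)+O_*(t_0t_j).$$
They converge to a random $T\in\sZ$, with $\|T-T_j\|\le Ct_j$. Let $\bar\mu$
be the average of the ergodic $\G$ invariant measures $(pT)_*\nu$ on $M$. Let
$\mathcal P_j$ be the standard partition of $\Ra^D$ into cubes of side $t_j$.
We claim that
\begin{equation}\label{entropy}
H_{\bar\mu}(\mathcal P_{j+1}\mid\mathcal P_j)\ge n\log\ell-C.
\end{equation}

Fix $j$. Extend $r^j$ by further independent digits to a uniform element $r$
of $I^n$. For $i>l$, Lemma \ref{transport} and \eqref{move} give
$u_i\in\sA_0$, depending on $T_j$ and $r_i$, with
$$pT_j\circ u_i=pT_j+t_jr_i\tau^{T_j}w_i+O_*(t_j^2).$$
The $u_i$ tend to the identity uniformly as $t_0\to0$, so composing $\tau$
with products of them changes it arbitrarily little in $L^q$. Let $\om$ be an
independent point with law $\tilde\nu$, and put $y=pT(u_n\cdots u_{l+1}\om)$.
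Since the $u_i$ preserve $\tilde\nu$, the point $y$ has law $\bar\mu$. If
$t_0$ is small enough, then by \eqref{frames}
$$y=pT_j(\om)+t_j\,\tau_\om\Big(\sum_{i\le n}r_iw_i\Big)+O_*(t_{j+1}).$$

Let $\zeta=(\om,r^0,\dots,r^{j-1})$, which is independent of $r$. A random
integer vector which is $O_*(1)$ has bounded entropy. Since
$\tau^{\pm1}=O_*(1)$, the last formula therefore gives
$$H(\mathcal P_j(y)\mid\zeta)\le C,\qquad
H(r\mid\mathcal P_{j+1}(y),\zeta)\le C.$$
The second inequality implies
$H(\mathcal P_{j+1}(y)\mid\zeta)\ge n\log\ell-C$. Conditioning does not
increase entropy, so \eqref{entropy} follows.

Thus $H_{\bar\mu}(\mathcal P_j)\ge j(n\log\ell-C)$, while at most $Ct_j^{-n}$
cubes of $\mathcal P_j$ meet $M$. Let $\beta>0$, and let $\mu_j$ be the
restriction of $\bar\mu$ to the cubes of measure at most $t_j^{n-\beta}$.
There are at most $t_j^{\beta-n}$ other cubes. Comparing entropies, we see
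that for large $j$ their total measure is at most $C/(\beta\log\ell)$.

Spread the mass of $\mu_j$ in each cube uniformly over a ball of radius $t_j$
in $M$ which meets the cube. This gives a measure $f_j\mu$ with
$f_j\le Ct_j^{-\beta}$. Let $L>1$ be a Lipschitz constant for $\rho(S)$, and
let $k$ be the largest integer with $L^k\le t_j^{-1/2}$. Then
$m_0^{*k}*\mu_j-m_0^{*k}*(f_j\mu)\to0$ weakly as $j\to\infty$. By (T), the
density of the second measure is within $C\lambda_0^kt_j^{-\beta}$ of a
constant in $L^2(\mu)$. This tends to zero if $\beta$ is small in terms of
$\lambda_0$ and $L$. On the other hand $m_0^{*k}*\mu_j\le\bar\mu$, since
$\bar\mu$ is invariant. For large $\ell$ we conclude that
$\bar\mu\ge\frac12\mu$. By uniqueness of the ergodic decomposition,
$(pT)_*\nu=\mu$ with probability at least $\frac12$.

For each such $T$, Lemma \ref{liftT} gives $z=\exp\xi\in Z$ with $pz=pT$, and
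$\xi\to0$ as $t_0\to0$. By Lemma \ref{derivative}, for small $t_0$,
$$\Big|t_0\inv d_0(\xi)-\sum_{i\le l}r^0_iw_i\Big|\le C/\ell.$$
So at least half of the points of the grid $I^l$ lie within $C/\ell$ of the
span of $d_0(\fz)$. For a proper subspace this proportion is $O(1/\ell)$.
Taking $\ell$ large proves the theorem.
\end{proof}

\section{\bf Final arguments}\label{sec:final}

\subsection{Assembling a Lie group}
We now show that $J$, the groups $U^\chi$ and the identity component $Z^0$
generate a Lie group. For continuous actions, results of this type are
central to \cite{SV,DSVX}. Here the presence of $J$ allows a short argument
by crossing walls. We work in the Polish group $\sA=J\ltimes\sA_0$. The
centralizer of $J$ in $\sA$ is the product of $Z$ and the finite center of
$J$, so it is a Lie group. A {\em Lie subgroup} of a Polish group will mean
a second countable Lie group with a continuous injective homomorphism into it.

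\begin{lemma}\label{extension}
Let $E$ be a Polish group and $\theta$ a continuous homomorphism from $E$ to
a Lie group, whose kernel is a Lie group. Then finitely many connected Lie
subgroups $E_i$ of $E$ generate a connected Lie subgroup, whose Lie algebra
is generated by those of the $E_i$.
\end{lemma}

\begin{proof}
The groups $\theta(E_i)$ generate a connected Lie subgroup $Q$. The group
$E'=\{(e,g)\in E\times Q:\theta(e)=g\}$ is Polish and maps onto $Q$ with
kernel $\ker\theta$. By the open mapping theorem it is an extension of a Lie
group by a Lie group, hence a Lie group \cite{MZ}. The $E_i$ embed
continuously in $E'$, where the statement is standard.
\end{proof}

\begin{theorem}\label{lie}
The subgroup $L$ of $\sA$ generated by $J$, $Z^0$ and all $U^\chi$ is a
connected Lie subgroup. We have $L=J\ltimes H$ with $H=L\cap\sA_0$ connected.
The nonzero weight spaces of $A$ in $\fh=\Lie(H)$ are those of the algebras
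$\fu^\chi=\Lie(U^\chi)$, and $\fh^J=\fz$.
\end{theorem}

\begin{proof}
Let $J^\chi$ be the unipotent subgroup of $J$ given by the roots in $\chi$,
and let $J_a$ be the subgroup contracted by $a$. By Proposition \ref{groups},
$N^\chi=J^\chi\ltimes U^\chi$ and $N_a=J_a\ltimes U_a$ are Lie subgroups
normalized by $A$. The group $N_a$ is nilpotent and simply connected, since
it is contracted by $a$, and its Lie algebra is
$\bigoplus_{\chi(a)<0}\fn^\chi$. If $-\chi$ contains no weight we put
$N^{-\chi}=1$.

Consider two adjacent chambers, separated by the wall $\ker\chi$, and choose
a point $b$ of their common face lying on no other wall. The groups $N^\psi$
with $\psi(b)<0$ generate a nilpotent Lie subgroup $N_b^-$, and those with
$\psi(b)>0$ generate $N_b^+$. Each of $N_b^\pm$ is normalized by $A$, $N^\chi$
and $N^{-\chi}$, as one sees inside a suitable $N_a$. Since all factors of $J$
have rank at least two, $b$ projects nontrivially to each factor. So $N_b^-$
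and $N_b^+$ together generate a group containing $J$.

Let $E$ be the common normalizer of $N_b^\pm$ in $\sA$, topologized as a
closed subgroup of $\sA\times\Aut(N_b^-)\times\Aut(N_b^+)$. The kernel of its
projection to the last two factors is a closed subgroup of the centralizer of
$J$. By Lemma \ref{extension}, the groups $A$ and $N^{\pm\chi}$ generate a
connected Lie subgroup $L_b$. It centralizes $\ker\chi$, and its Lie algebra
$\fl_b$ is a sum of weight spaces for $A$. Writing $\fl_b^0$ for the zero
weight space, we claim that
\begin{equation}\label{rankone}
\fl_b=\fn^\chi\oplus\fl_b^0\oplus\fn^{-\chi}.
\end{equation}

Let $\xi\in\fl_b$ have weight in $\chi$, and let $\chi(a)<0$. Subtracting the
projection of $\xi$ to $\Lie(J)$, we may assume $u=\exp(t\xi)\in\sA_0$. The
elements $a^kua^{-k}$ tend to the identity of $L_b$ exponentially. By the
Chow--Rashevskii theorem in its ball--box form, they are products of boundedly
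many elements of $A$, $J^{\pm\chi}$ and $U^{\pm\chi}$ of size $O(e^{-ck})$.
Collecting the factors from $J$, whose product is trivial, we write them as
bounded products of elements $gu_vg\inv$ with $g$ bounded and
$|v|=O(e^{-ck})$. By \eqref{move} and Lemma \ref{maximal}, $u\in U^\chi$ for
all $t$. The same applies to $-\chi$, and \eqref{rankone} follows.

The connected group $L_b^0$ with Lie algebra $\fl_b^0$ centralizes $A$, and
so normalizes every $N^\psi$. The same is true of the identity component
$Z_J(A)^0$ of the centralizer of $A$ in $J$. It is true of $Z^0$ as well,
since Lemma \ref{transport} and \eqref{unique} give $zu_vz\inv=u_{\Phi(v)}$
for $z$ near $\Id$. Apply Lemma \ref{extension} to the common normalizer of
all the $N^\psi$. It shows that $Z^0$, $Z_J(A)^0$ and the finitely many
groups $L_b^0$ generate a connected Lie subgroup $L_0$.

For Lie subgroups $E_1,\dots,E_k$, let $[E_1\cdots E_k]$ be the filter on
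$\sA$ generated by products of neighborhoods of their identities. It does not
change if we exchange two adjacent factors one of which normalizes the other.
Nor does it change if we replace a factor by Lie subgroups of it whose Lie
algebras span its own. Put $\mathcal G_a=[N_aL_0N_{a\inv}]$. If $b$ lies on a
face of the chamber of $a$ and $\chi(a)<0$, then \eqref{rankone} gives
$$\mathcal G_a=[N_b^-N^\chi L_0N^{-\chi}N_b^+]=[N_b^-L_bL_0N_b^+].$$
The last expression is the same for both sides of the wall. So
$\mathcal G=\mathcal G_a$ is independent of $a$.

It follows that $\mathcal G$ is symmetric and absorbs each $[N^\chi]$ and
$[L_0]$ on the left. Hence $\mathcal G\mathcal G=\mathcal G$. It is invariant
under conjugation by $L_0$ and, by the displayed formula, by each $N^\chi$.
These groups generate $L$. So $\mathcal G$ is the filter of neighborhoods of
the identity for a group topology on $L$. This topology is Hausdorff,
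connected, locally connected and locally compact. By Sard's theorem, every
Lie quotient of $L$ has dimension at most
$\dim(N_a\times L_0\times N_{a\inv})$. So $L$ is finite dimensional and,
being locally connected, is a Lie group \cite{MZ}.

The product map $N_a\times L_0\times N_{a\inv}\to L$ has constant rank and its
image has interior, so it is a submersion. Since $L_0$ centralizes $A$, this
identifies the nonzero weight spaces. The inclusion $J\to L$ is continuous
and splits the projection $L\to J$, so $H$ is connected. Finally, a one
parameter subgroup of $H$ which centralizes $J$ lies in $Z^0$.
\end{proof}

\subsection{Transitivity}

\begin{lemma}\label{orbitmap}
There are $c>0$ and a surjective map of modules $\varpi:\fh\to V$, with kernel
$\Lie(K)$, such that for small $\xi\in\fh$
$$p\circ\exp\xi=p+\tau\varpi(\xi)+O_*(|\xi|^{1+c}).$$
\end{lemma}

\begin{proof}
By Theorem \ref{lie}, $\fh$ has a basis $\xi_i$ consisting of elements of
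$\fz$ and $J$-conjugates of weight vectors in the $\fu^\chi$. For each of
these there is $w_i\in V$ with
$$p\circ\exp(t\xi_i)=p+t\,\tau w_i+O_*(|t|^{1+c}),\qquad
\tau\circ\exp(t\xi_i)=\tau+O_*(|t|^c).$$
In the first case this follows from Lemma \ref{derivative} and
\eqref{frames}. In the second it follows from \eqref{move} and Proposition
\ref{groups}(4). Put $\varpi(\xi_i)=w_i$ and write $\exp\xi$ as a product of
elements $\exp(t_i\xi_i)$. This gives the expansion. The expansion determines
$\varpi$, so $\varpi$ is $J$ equivariant.

The image of $\varpi$ contains every $V^\chi$ and $d_0(\fz)$, so it is $V$ by
Theorem \ref{span}. The kernel meets no $\fu^\chi$, so it is a trivial module
and lies in $\fz$. By Lemma \ref{derivative}, $d_0(\xi)=0$ exactly when
$p\circ\exp(t\xi)=p$ for all $t$. By ergodicity, an element $z\in Z$ with
$pz=p$ lies in $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $\G$]
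The group $K$ centralizes $J$ and normalizes $Z^0$ and each $U^\chi$. So the
Lie group $L'=K\ltimes L$ acts on the measure algebra of $\Omega$. By
\cite{Ma2} we may realize this as a Borel action on points.

Consider the maps $F_\om:H\to M$ given by $F_\om(l)=p(l\om)$. Integrate the
estimate of Lemma \ref{orbitmap} over the balls $|\xi|\le2^{-k}$ and apply
the Borel--Cantelli lemma. We find that, for almost every $\om$, the map
$F_\om$ is approximately differentiable at the identity with surjective
derivative $\tau_\om\varpi$. Since $H$ preserves $\tilde\nu$, Fubini's theorem
shows that for almost every $\om$ it has a surjective approximate derivative
at almost every point of $H$. By \cite[3.1.8 and 3.1.16]{Fe}, almost all of
$H$ is then covered by countably many sets on which $F_\om$ agrees with a
$C^1$ submersion. So $F_\om$ sends Haar measure to a measure absolutely
continuous with respect to $\mu$.

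Averaging over $K$ gives a measure on a fiber $\{h\}\times X$ which is
absolutely continuous with respect to $\nu$. Averaging next over $J$ gives a
measure which is absolutely continuous with respect to $\tilde\nu$ and is
carried by the orbit $L'\om$. So this orbit has positive measure, and it is
conull by ergodicity.

Thus $\Omega$ is a homogeneous space of $L'$ with a finite invariant measure,
and $\Omega\to J/\G$ agrees almost everywhere with an equivariant map. Let
$\widehat M$ be the fiber over the identity coset. It is a homogeneous space
of $(\G\times K)\ltimes H$ with a finite invariant measure. The $J$-space
$\Omega$ is induced both from $X$ and from $\widehat M$, compatibly with the
map to $J/\G$ and the action of $K$. So $X\cong\widehat M$ as measure spaces
with an action of $\G\times K$.

The identity component of $K$ lies in $Z^0\subset H$. Hence the $H$-orbits in
$\widehat M$ are open. They have equal measure, so there are finitely many.
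The Lie algebra of the stabilizer in $H$ defines a $J$ equivariant map from
$\Omega$ to the Grassmannian of $\fh$. A $J$ invariant probability on a
Grassmannian is carried by fixed points, by recurrence for unipotent
elements. So this map is constant. Its value is then an ideal acting
trivially on $\Omega$, hence zero. Therefore each $H$-orbit in $\widehat M$
is of the form $H/\Lambda_i$ with $\Lambda_i$ a lattice.

The groups $\G$ and $K$ normalize $H$, so they act affinely on $\widehat M$.
Finally $M\cong K\backslash X\cong K\backslash\widehat M$, and
$\fh/\Lie(K)\cong V$ by Lemma \ref{orbitmap}.
\end{proof}

\subsection{Actions of the connected group}\label{sub:J}

\begin{proof}[Proof of Theorem \ref{main} for $J$]
Construct $X$ as in subsection \ref{sub:jets}, using Theorem
\ref{superrigid} for $J$. Then $J$ acts ergodically on $X$, commuting with
$K$. Choose a lattice $\G<J$. It is ergodic on $X$ by (M), so the preceding
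arguments apply to it.

For $g\in J$ define $\hat g\in\sA_0$ by $\hat g(h,x)=(h,h\inv ghx)$.
Conjugation by $g_0\in J$ sends $\hat g$ to the element associated with
$g_0gg_0\inv$. Let $g=\exp\xi$, where $\xi$ is a root vector with root in
$\chi$. Then $\hat g$ commutes with $\ker\chi$, and
$p\circ\hat g-p=O_*(|\xi|)$. By Lemma \ref{maximal}, $\hat g\in U^\chi$.
These elements generate $J$, so $g\mapsto\hat g$ is a continuous homomorphism
$J\to H$. Under the isomorphism $X\cong\widehat M$, the action of $g$ becomes
translation by $\hat g$. By ergodicity $\widehat M$ is a single orbit
$H/\Lambda$, and $M\cong K\backslash H/\Lambda$.
\end{proof}

\end{document}
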